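\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[top=25mm,bottom=25mm,left=20mm,right=20mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools,enumitem,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Pointwise ergodic theorems along entire functions]{Pointwise ergodic theorems along entire functions\\ and positive combinations of powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $(\lfloor h(n)\rfloor)_{n\in\Z_+}$ is universally $L^p$-good for all $p\in(1,\infty]$ whenever $h$ is a transcendental entire function with nonnegative Taylor coefficients and logarithmic order less than $3/2$. No regularity or Diophantine condition is placed on the coefficients, so this is a version of Bourgain's polynomial ergodic theorem in infinite degree. The sign condition cannot be dropped. In the same growth range, the theorem holds for every superpolynomial function $\int x^s\,d\sigma(s)$ with $\sigma\ge0$, and for the functions $\exp((\log x)^cL(\log x))$ left open by Daskalakis, Mirek and Wierdl.

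The main tool is an inverse theorem for Weyl sums of length $N$ with an arbitrary polynomial phase of degree up to $(\log N)^{1/2-o(1)}$. Its proof uses Bessel's inequality and entropy in place of Vinogradov's mean value theorem. We combine it with a multifrequency circle method in which the degree is unbounded.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and main results}
Let $T$ be an invertible measure-preserving transformation of a measure space $(X,\mu)$. For a real function $h$, consider the averages
\[
A_{N;T}^{\lfloor h\rfloor}f(x)\coloneqq\frac1N\sum_{n=1}^Nf\big(T^{\lfloor h(n)\rfloor}x\big),\qquad x\in X.
\]
The sequence $(\lfloor h(n)\rfloor)_{n\in\Z_+}$ is \emph{universally $L^p$-good} if these averages converge almost everywhere whenever $\mu(X)=1$ and $f\in L^p(X)$. The problem of deciding which sequences are good goes back to Bellow \cite{Bel}. Bourgain \cite{B1,B3} showed that every real polynomial gives a good sequence for $p>1$. Nonintegral powers and large classes of Hardy field functions of polynomial growth were treated in \cite{Wphd,BKQW}. Lacunary sequences are bad \cite{Bellow}, while random constructions give good sequences of almost exponential growth \cite{B1,JLW}.

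For functions given in advance, the polynomial range was passed only recently. Daskalakis, Mirek and Wierdl \cite{DMW} proved that $h(x)=\exp((\log x)^c)$ gives a good sequence for $1<c<8/7$ and $p>1$. Their proof needs two-sided bounds for an unbounded number of derivatives of $h$, and for this reason they leave open even the functions $\exp((\log x)^cL(\log x))$ with $L$ slowly varying.

The theory of uniform distribution suggests that an upper bound on growth could replace such detailed information. An entire function $h$ has \emph{logarithmic order} less than $c_0$ if $\log|h(z)|\le(\log|z|)^c$ for some $c<c_0$ and all large $|z|$. Rauzy \cite{Rauzy} proved that $(h(n))_{n\in\Z_+}$ is equidistributed modulo one for every real transcendental entire function of logarithmic order less than $5/4$, and Baker \cite{Baker} raised this to $4/3$. For the particular function $\exp((\log x)^c)$, Karatsuba \cite{Kar} had reached $c<3/2$. We obtain a pointwise ergodic theorem of this type in the whole of Karatsuba's range.

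\begin{theorem}\label{thm:main}
Let $h(z)=\sum_{j\ge0}\alpha_jz^j$ be a transcendental entire function of logarithmic order less than $3/2$, with all $\alpha_j\ge0$. Then $(\lfloor h(n)\rfloor)_{n\in\Z_+}$ is universally $L^p$-good for every $p\in(1,\infty]$.
\end{theorem}

Theorem \ref{thm:main} is a special case of a result about the following two classes.

\begin{definition}\label{def:classes}
\leavevmode
\begin{enumerate}[label*={\arabic*.},itemsep=3pt]
\item The class $\mathcal P$ consists of the functions
\[
h(x)=\int_\R x^s\,d\sigma(s),\qquad x\ge1,
\]
where $\sigma$ is a finite positive measure whose support is unbounded above, and $h(x)\le\exp((\log x)^c)$ for some $c<3/2$ and all large $x$.
\item The class $\mathcal A$ consists of the functions equal to $\exp(\rho(\log x))$ for large $x$, where $\rho$ is real and satisfies two conditions. First, $\rho'(u)-\rho(u)/u\to\infty$ as $u\to\infty$. Second, for some $c<3/2$ and all large $u$, the function $\rho$ extends holomorphically to the disc $|w-u|\le u/2$ and is bounded there by $u^c$.
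\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:mainq}
Let $h\in\mathcal P\cup\mathcal A$ and $p\in(1,\infty)$. There is $C=C(h,p)$ such that, for every invertible measure-preserving transformation $T$ of a $\sigma$-finite measure space $(X,\mu)$ and every $f\in L^p(X)$,
\begin{equation}\label{eq:max}
\big\|\sup_{N\in\Z_+}\big|A_{N;T}^{\lfloor h\rfloor}f\big|\big\|_{L^p(X)}\le C\|f\|_{L^p(X)}.
\end{equation}
Moreover, $A_{N;T}^{\lfloor h\rfloor}f$ converges almost everywhere to the limit $f^*$ of the Birkhoff averages of $f$.
\end{theorem}

We add some comments on the scope of this theorem.
\begin{enumerate}[label*={\arabic*.},itemsep=3pt]
\item The class $\mathcal P$ is closed under sums and products. It contains
\[
\sum_{j\ge0}2^{-j^4}x^j,\qquad\prod_{j\ge1}\big(1+2^{-j^3}x\big),\qquad\Gamma(1+\log x),\qquad x^{\log\log x},\qquad\exp((\log x)^c)\quad(1<c<3/2).
\]
For the last two, note that $u\log u$ and $u^c$ are Laplace exponents of stable laws with no positive jumps.

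\item The class $\mathcal A$ contains $\exp((\log x)^cL(\log x))$ when $1<c<3/2$ and $L(u)$ is $(\log u)^A$, or $\exp(A(\log u)^B)$ with $0<B<1$, or an iterated logarithm. This gives convergence and the maximal inequality for the functions in the last comment of \cite[Section 1.1]{DMW}.

\item A function in Theorem \ref{thm:main} may agree up to $o(1)$ with rational polynomials, of larger and larger degrees, on arbitrarily long ranges of scales. An example is $\sum_jx^j/D_j$ with very rapidly increasing integers $D_j$. On each such range the averages have many major arcs, so a one-frequency argument like that of \cite{DMW} does not apply.

\item Growth alone is not sufficient. In Remark \ref{rem:signs} we construct an increasing, superpolynomial entire function, of logarithmic order less than every $c_0>1$, for which the conclusion fails for all $p<\infty$.

\item We do not pass the exponent $3/2$, which corresponds to the Korobov--Vinogradov barrier for Weyl sums. We also do not treat $p=1$, or the variational estimates that \cite{DMW} obtains for its sequences.
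\end{enumerate}

\subsection{Proof strategy for Theorem \ref{thm:mainq}}
Nothing is known about the individual Taylor coefficients of $h$, so we need an estimate that is valid for every polynomial phase.

\begin{theorem}\label{thm:weyl}
There is an absolute constant $C$ with the following property. Let $N\ge C$ and $k$ be positive integers, and let $\Lambda\ge\log\log N$ satisfy $k^2\Lambda^{20}\le\log N$. Suppose that $\alpha_1,\dots,\alpha_k\in\R$ and
\[
\Big|\frac1N\sum_{n=1}^Ne(\alpha_1n+\dots+\alpha_kn^k)\Big|\ge\eta\ge e^{-\Lambda}.
\]
Then there are integers $a_1,\dots,a_k$ and $q\ge1$ with $\gcd(a_1,\dots,a_k,q)=1$ such that
\[
q\le e^{Ck^2}\eta^{-k}\qquad\text{and}\qquad|\alpha_j-a_j/q|\le(C/\eta)^kN^{-j}\quad\text{for }1\le j\le k.
\]
\end{theorem}

The classical mean value theorem carries a constant of size $\exp(k^{3+o(1)})$; see \cite{V,ACK}. For a general polynomial it is therefore useful when $\log N$ exceeds about $k^3$, which corresponds to logarithmic order $4/3$. The bilinear argument of \cite{Kar} reaches $\log N\approx k^2$, but it requires a positive proportion of the coefficients to have prescribed sizes.

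Like Vinogradov, we consider the translates $f(n+\cdot)$ of the phase $f$. We first sort them according to their behaviour on a very short interval, which produces about $\exp(k^2\Lambda^{18})$ classes. We then lengthen the interval in small steps. Two translates that separate during a step are almost orthogonal on the new piece. If the translates have large sums on that piece, Bessel's inequality shows that each class splits into few parts. An entropy argument controls the steps on which the sums are not large. Only $N^{o(1)}$ classes remain at the end, so two nearby translates lie in the same class, and this forces $f$ to be nearly periodic. Keeping a short list while extending step by step is an idea familiar from list decoding \cite{GL}, and the telescoping of entropy over scales is in the spirit of \cite{Tao}.

For a real function $g$ and for $F\colon\R\to\mathbb C$, put
\[
B_N^gF(x)\coloneqq\frac1N\sum_{n=1}^NF(x+g(n)),\qquad\widetilde B_N^gF(x)\coloneqq\frac1N\int_0^NF(x+g(y))\,dy,\qquad D_N^g\coloneqq B_N^g-\widetilde B_N^g.
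\]
Call $h$ \emph{nonresonant} if $h\in\mathcal A$, or if $h\in\mathcal P$ and $\sigma((0,\infty)\setminus\Z)>0$. Every other member of $\mathcal P$ differs by $o(1)$ from a power series as in Theorem \ref{thm:main}. Theorem \ref{thm:mainq} will follow from Birkhoff's theorem and the next comparison.

\begin{proposition}\label{prop:compare}
Let $h$ be nonresonant or a power series as in Theorem \ref{thm:main}. Let $p\in(1,\infty)$, $\lambda>1$ and $\D\coloneqq\{\lfloor\lambda^i\rfloor:i\in\Z_+\}$. Let $\psi$ be a Schwartz function whose Fourier transform is supported in an interval $[-H,H]$. Then there are numbers $\varepsilon_M\to0$ such that
\[
\big\|\sup_{N\in\D,\,N\ge M}|D_N^h(\psi*F)|\big\|_{L^p(\R)}\le\varepsilon_M\|F\|_{L^p(\R)}\qquad\text{for all }F\in L^p(\R).
\]
\end{proposition}

For nonresonant $h$, the symbols of $D_N^h$ decay fast enough to be summed over $\D$. For a power series they need not. In that case every offending scale comes from an integer polynomial $R$ which is nearly proportional to $h$. If $R$ has degree $k$ and height $e^t$, the growth condition forces $k\lesssim t^{1/3}$. Moreover, only denominators $q\gtrsim e^t$ are visible at bounded frequencies. The complete exponential sums then gain a factor $\exp(-c_1t^{2/3})$. We show that Bourgain's argument loses only a power of $t$, so the contributions of all the polynomials $R$ can be added.

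\subsection{Organization of the paper}
Section \ref{sec:notation} fixes notation and states the classical estimates that we use. Theorem \ref{thm:weyl} is proved in Section \ref{sec:weyl}. The nonresonant case of Proposition \ref{prop:compare} occupies Section \ref{sec:one}, and the case of power series occupies Sections \ref{sec:poly} and \ref{sec:series}. Section \ref{sec:final} contains the proof of Theorem \ref{thm:mainq} and the counterexample.

\section{Notation and classical estimates}\label{sec:notation}

\subsection{Basic notation}
We write $e(x)\coloneqq e^{2\pi ix}$ and $[N]\coloneqq\{1,\dots,N\}$, and $\|x\|$ is the distance from $x$ to $\Z$. The letters $C$ and $c_1$ denote large and small positive constants that may change between occurrences. These constants, and those implicit in $\lesssim$ and $O(\cdot)$, are absolute in Section \ref{sec:weyl}. Afterwards they may depend on $h,p,\lambda,\psi$. Terms $o(1)$ tend to zero as $N\to\infty$, with the same uniformity.

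The \emph{symbol} of $F\mapsto\int F(\cdot+y)\,d\nu(y)$ is $\int e(\xi y)\,d\nu(y)$. The symbols of $B_N^g$ and $\widetilde B_N^g$ are denoted by $m_N^g$ and $\widetilde m_N^g$. If $\nu$ has total variation $O(1)$ and its symbol is at most $\varepsilon$ on $[-H,H]$, then Plancherel's theorem and interpolation give
\begin{equation}\label{eq:interp}
\Big\|\int\psi*F(\cdot+y)\,d\nu(y)\Big\|_{p}\lesssim\varepsilon^{\vartheta}\|F\|_p,\qquad\vartheta\coloneqq2\min\{1/p,1-1/p\}.
\end{equation}

\subsection{Polynomials and analytic functions}
Let $g$ be a polynomial of degree at most $k$ with $\max_I|g|=1$ on an interval $I$. Bernstein's inequality gives
\begin{equation}\label{eq:bern}
|g(z)|\le\exp\big(Ck\min\{\sqrt v,\log(2+v)\}\big)\qquad\text{if }z\in\mathbb C,\ \operatorname{dist}(z,I)\le v|I|.
\end{equation}
In particular, for $I=[0,1]$ the absolute values of the coefficients of $g$ have sum at most $C^k$. Remez's inequality states that $|g|\ge(\varepsilon/4)^k$ on $I$ outside a set of measure at most $\varepsilon|I|$. Both can be found in \cite{BE}.

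We also use Cartan's estimate \cite[Chapter I, Theorem 11]{Levin}. Let $\phi$ be holomorphic in $|z-t_0|\le2eR$ and bounded there by $M|\phi(t_0)|$, where $t_0\in\R$. Then, for $0<\varepsilon<1/2$,
\begin{equation}\label{eq:cartan}
|\phi(t)|\ge|\phi(t_0)|M^{-C\log(1/\varepsilon)}
\end{equation}
for all $t\in[t_0-R,t_0+R]$ outside a set of measure at most $8\varepsilon R$.

\subsection{Exponential sums and integrals}
We use the Kusmin--Landau inequality and van der Corput's derivative tests as in \cite{GK}. For $\gcd(a_1,\dots,a_k,q)=1$ and real $\beta_j$ we have
\begin{equation}\label{eq:hua}
\Big|\frac1q\sum_{n\in[q]}e\Big(\sum_{j\in[k]}\frac{a_jn^j}q\Big)\Big|\le e^{Ck}q^{-1/k},\qquad
\Big|\int_0^1e\Big(\sum_{j\in[k]}\beta_ju^j\Big)du\Big|\le32\big(\max_j|\beta_j|\big)^{-1/k}.
\end{equation}
The first bound is Hua's, with the constant of \cite{Chen}. The second is Vinogradov's \cite[Chapter 1]{ACK}.

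Suppose that the nonconstant coefficients of a polynomial $R$ lie in $q^{-1}\Z$, and that $G$ has total variation $V$ on $[0,N]$. Comparing the sum over each residue class with an integral gives
\begin{equation}\label{eq:factor}
\frac1N\sum_{n\in[N]}e(R(n)+G(n))=\Big(\frac1q\sum_{n\in[q]}e(R(n))\Big)\int_0^1e(G(Nu))\,du+O\Big(\frac{q(1+V)}N\Big).
\end{equation}

\subsection{The function $h$}\label{sub:h}
We extend $h$ to a locally bounded Borel function on $[0,\infty)$, keeping the natural extension for power series. Increasing $c$ if necessary, we assume that $c\in[4/3,3/2)$. For large $x$, the function $h$ is increasing and convex, $xh'(x)\ge h(x)$, and $h$ extends holomorphically with
\begin{equation}\label{eq:holo}
|h(z)|\le\exp((\log2x)^c)\qquad\text{for }|z-x|\le x/2.
\end{equation}
Indeed, in the class $\mathcal P$ we have $|h(z)|\le h(|z|)$. In the integrals for $xh'-h$ and $x^2h''$, the range $s\le1$ contributes $O(x)$, while the rest is positive and superpolynomial. In the class $\mathcal A$ we have $\rho(u)/u\to\infty$, hence $\rho'(u)\to\infty$, and Cauchy's estimates give $\rho'(u)=O(u^{c-1})$ and $\rho''(w)=O(u^{c-2})$ for $|w-u|\le u/4$.

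We put
\[
\chi\coloneqq\frac{3-2c}{50},\qquad\eta_N\coloneqq\exp(-(\log N)^\chi).
\]
For large $N$, Theorem \ref{thm:weyl} applies with $\Lambda=2(\log N)^\chi$ to sums of length between $N^{1/3}$ and $N$, with $k=O((\log N)^{c-1})$ and $\eta\ge\eta_N/2$. In this range both $q$ and $(C/\eta)^k$ are at most $N^{o(1)}$.

\section{Weyl sums of large degree: Proof of Theorem \ref{thm:weyl}}\label{sec:weyl}

Write $f(t)\coloneqq\sum_{j\in[k]}\alpha_jt^j$, $L\coloneqq\log N$ and $\kappa\coloneqq e^{-3\Lambda}$. Note that $k\le L\le e^\Lambda$ and that $\Lambda$ is large. Define
\[
x_0\coloneqq\exp(\Lambda^{18}),\qquad\lambda_i\coloneqq\frac{\Lambda^4\log x_i}L,\qquad x_{i+1}\coloneqq e^{\lambda_i}x_i,\qquad J_i\coloneqq[x_i,x_{i+1}],\qquad d_i\coloneqq\frac{\sqrt{\log x_i}}{\Lambda^5}.
\]
Let $s$ be the least index with $x_s\ge N$. Then $s\lesssim L\Lambda^{-4}\log L\le L\Lambda^{-3}$. For $i<s$ we have
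\begin{equation}\label{eq:param}
L^{-1}\le\lambda_i\le\Lambda^4,\qquad|J_i|\ge\frac{x_{i+1}}{2L},\qquad1\le d_i^2=L\Lambda^{-14}\lambda_i.
\end{equation}

For $n\in[N]$, let $F_n(t)$ be obtained from the polynomial $f(n+t)-f(n)$ by replacing each coefficient by its fractional part. A subset of $[N]$ is an \emph{$i$-cluster} if any two of its elements $n,n'$ satisfy
\[
\big|t(F_n-F_{n'})'(t)\big|\le x_i^{1/2}\qquad\text{for all }t\in[0,x_i].
\]
We call $n$ \emph{$i$-large} if $|\sum_{t\in J\cap\Z}e(F_n(t))|\ge\kappa|J_i|$ for some interval $J\subseteq J_i$.

\subsection{Step 1: Splitting a cluster}

\begin{lemma}\label{lem:split}
Let $i<s$. Every $i$-cluster can be partitioned into at most $\exp(Cd_i^2)$ sets which are $(i+1)$-clusters. If all its elements are $i$-large, then $3\kappa^{-2}$ sets suffice.
\end{lemma}

\begin{proof}
Write $A=x_i^{1/2}$ and $d=d_i$. For $n,n'$ in the cluster, put $g=F_n-F_{n'}$ and $\phi_{n,n'}(t)=tg'(t)$. It suffices to split the cluster into sets within which $\max_{J_i}|\phi_{n,n'}|\le A$. Since
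\[
k(\sqrt{\lambda_i}+\lambda_i)\le2k\Lambda^2\sqrt{\lambda_i}\le2d/\Lambda,
\]
inequality \eqref{eq:bern} gives
\begin{equation}\label{eq:disc}
|\phi_{n,n'}(z)|\le Ae^d\qquad\text{for }|z-x_i|\le10|J_i|.
\end{equation}

Fix $n'$. By \eqref{eq:disc}, the $l$-th Taylor coefficient of $u\mapsto\phi_{n,n'}(x_i+|J_i|u)$ is at most $Ae^d10^{-l}$ in absolute value. The terms with $l>d+1$ contribute at most $A/9$ on $[0,1]$. We sort the elements $n$ by locating each remaining coefficient in an interval of length $A/(2d+4)$. This gives at most $(Cde^d)^{d+2}$ sets and proves the first assertion.

For the second, choose a maximal subset $\mathcal S$ of the cluster in which distinct elements satisfy $\max_{J_i}|\phi_{n,n'}|>A/2$. By the triangle inequality, it suffices to show that $|\mathcal S|\le3\kappa^{-2}$.

Take distinct $n,n'\in\mathcal S$. Apply \eqref{eq:cartan} at a point where $|\phi_{n,n'}|$ is largest on $J_i$, with $R=|J_i|$, $M=2e^d$ and $\varepsilon=\kappa^3$. Outside a set of measure $8\kappa^3|J_i|$ we obtain
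\[
|\phi_{n,n'}|\ge Ae^{-C\Lambda d}\ge x_i^{1/4},\qquad\text{and hence}\qquad|g'|\ge x_i^{1/4}/x_{i+1}.
\]
Also $|g'|\le Ae^d/x_i\le1/2$ on all of $J_i$. Any interval $J\subseteq J_i$ splits into $O(k)$ intervals on which $g'$ is monotone and the lower bound for $|g'|$ either holds throughout or fails throughout. The Kusmin--Landau inequality and \eqref{eq:param} yield
\begin{equation}\label{eq:orth}
\Big|\sum_{t\in J\cap\Z}e(g(t))\Big|\le C\big(\kappa^3+kLx_i^{-1/4}\big)|J_i|\le\tfrac12\kappa^2|J_i|.
\end{equation}

For $n\in\mathcal S$, let $v_n$ be the restriction of $e(F_n)$ to an interval witnessing that $n$ is $i$-large, multiplied by a unimodular constant so that $\sum_tv_n(t)\ge\kappa|J_i|$. The interval $J_i$ contains at most $1.1|J_i|$ integers. By the Cauchy--Schwarz inequality and \eqref{eq:orth},
\[
\big(|\mathcal S|\kappa|J_i|\big)^2\le1.1|J_i|\Big\|\sum_{n\in\mathcal S}v_n\Big\|_{\ell^2}^2\le\big(1.21|\mathcal S|+0.55\kappa^2|\mathcal S|^2\big)|J_i|^2.
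\]
Thus $|\mathcal S|\le3\kappa^{-2}$.
\end{proof}

\subsection{Step 2: Most steps are large}

\begin{lemma}\label{lem:entropy}
There is a set $\mathcal G\subseteq[N]$ with $|\mathcal G|\ge\eta N/2$ such that, for every $n\in\mathcal G$,
\[
\sum_{i<s:\ n\text{ is not $i$-large}}d_i^2\lesssim L\Lambda^{-6}.
\]
\end{lemma}

\begin{proof}
For a dyadic interval $I=[m2^b,(m+1)2^b)$ with $b\ge0$, put $S(I)=\sum_{n\in I\cap[N]}e(f(n))$. Place unit mass on a dyadic interval containing $[N]$. Then repeatedly divide the mass of each interval between its two halves, in proportion to the values of $|S|$ on them. By the triangle inequality, this produces a probability measure $\nu$ on $[N]$ with
\begin{equation}\label{eq:frostman}
\eta N\nu(I)\le|S(I)|\qquad\text{for every dyadic interval }I.
\end{equation}
In particular $\nu(n)\le(\eta N)^{-1}$.

For a power of two $\ell$, let $\nu_\ell$ be the probability density on $\Z$ obtained by averaging $\nu$ over the dyadic intervals of length $\ell$. Its entropy $\mathcal H(\ell)=-\sum_n\nu_\ell(n)\log\nu_\ell(n)$ lies between $\log(\eta N)$ and $\log(N+\ell)$. For $\ell\le\ell'$, the inequality $\log y\ge2(1-y^{-1/2})$ gives
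\begin{equation}\label{eq:hell}
\|\sqrt{\nu_\ell}-\sqrt{\nu_{\ell'}}\|_{\ell^2}^2\le\sum_n\nu_\ell(n)\log\frac{\nu_\ell(n)}{\nu_{\ell'}(n)}=\mathcal H(\ell')-\mathcal H(\ell).
\end{equation}

Choose powers of two $\ell_i\in(|J_i|/8,|J_i|/4]$ and $\ell_i'\in[Lx_{i+1},2Lx_{i+1})$, and a multiple $b_i$ of $\ell_i$ in $[x_i+\ell_i,x_i+2\ell_i]$. Put
\[
E_i\coloneqq\{n\ge0:\nu_{\ell_i}(n+b_i)<(LN)^{-1}\}.
\]
The dyadic interval $I$ of length $\ell_i$ containing $n+b_i$ lies in $n+J_i$. If $n\in[N]\setminus E_i$, then \eqref{eq:frostman} gives $|S(I)|\ge\eta\ell_i/L\ge\kappa|J_i|$, so $n$ is $i$-large.

We have $\sum_{n\in E_i}\nu_{\ell_i}(n+b_i)\le2/L$, because the sum has at most $2N$ nonzero terms if $\ell_i\le N$, and none otherwise. Also
\[
\|\sqrt{\nu_{\ell_i'}}-\sqrt{\nu_{\ell_i'}(\cdot+b_i)}\|_{\ell^2}^2\le\|\nu_{\ell_i'}-\nu_{\ell_i'}(\cdot+b_i)\|_{\ell^1}\le2b_i/\ell_i'\le2/L.
\]
The set $E_i$ is a union of dyadic intervals of length $\ell_i$. Hence \eqref{eq:hell} and the triangle inequality in $\ell^2(E_i)$ give
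\[
\nu(E_i)=\sum_{n\in E_i}\nu_{\ell_i}(n)\lesssim L^{-1}+\mathcal H(\ell_i')-\mathcal H(\ell_i).
\]

Both $\log\ell_i$ and $\log\ell_i'$ equal $\log x_i+O(\Lambda^4)$. So the indices $i$ for which a given increment $\mathcal H(2\ell)-\mathcal H(\ell)$ occurs on the right satisfy $\sum\lambda_i\lesssim\Lambda^4$. All these increments are nonnegative, and their sum is at most $\log(N+2Lx_s)-\log(\eta N)\lesssim\Lambda^4$. Since also $\sum_{i<s}\lambda_i\le2L$, we get $\sum_{i<s}\lambda_i\nu(E_i)\lesssim\Lambda^8$. By \eqref{eq:param}, this says that $\sum_{i<s}d_i^2\nu(E_i)\lesssim L\Lambda^{-6}$. Markov's inequality provides $\mathcal G$ with $\nu(\mathcal G)\ge1/2$, and then $|\mathcal G|\ge\eta N/2$.
\end{proof}

\subsection{Step 3: Two nearby translates agree}
Locating each coefficient of $F_n$ in an interval of length $k^{-2}x_0^{-k}$ partitions $[N]$ into at most $\exp(Ck^2\Lambda^{18})$ sets which are $0$-clusters. We further sort the elements of $\mathcal G$ by the set of indices $i<s$ for which they are $i$-large, and apply Lemma \ref{lem:split} for $i=0,\dots,s-1$. By Lemma \ref{lem:entropy}, the number of resulting $s$-clusters is at most
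\[
\exp(Ck^2\Lambda^{18})\cdot2^s\cdot(3\kappa^{-2})^s\cdot\exp(CL\Lambda^{-6})\le\exp(CL\Lambda^{-2})=N^{o(1)}.
\]
One of them has $N^{1-o(1)}$ elements, so it contains some $n$ and $n+m$ with $1\le m\le N^{o(1)}$.

Translating $F_{n+m}-F_n$ back by $n$ and using \eqref{eq:bern}, we obtain
\[
\Delta f(t)\coloneqq f(t+m)-f(t)=\gamma(t)+\sum_{j=0}^kg_jt^j,\qquad\gamma\in\Z[t],\qquad\sum_{j\in[k]}|g_j|N^j\le C^kx_s^{1/2}\le N^{2/3}.
\]
The Bernoulli numbers $\mathsf B_l$ satisfy $(l+1)!\mathsf B_l\in\Z$ and $|\mathsf B_l|\le l!$, and their generating function gives
\[
mf'=\sum_{l=0}^{k-1}\mathsf B_lm^l\frac{(\Delta f)^{(l)}}{l!}.
\]
Put $q=m(k!)^2\le N^{o(1)}$ and compare the coefficients of $t^{j-1}$. Since $\gamma^{(l)}/l!\in\Z[t]$, there are integers $a_j$ with
\begin{equation}\label{eq:rough}
|\alpha_j-a_j/q|\le N^{5/3-j}\sum_{l\ge0}(mk/N)^l\le2N^{5/3-j},\qquad2\le j\le k.
\end{equation}

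\subsection{Step 4: Sharpening the approximation}
Let $G(t)=f(t)-\sum_{j=2}^ka_jt^j/q$ and $\mu=\max_{[0,N]}|G''|$. By \eqref{eq:rough}, $\mu\le N^{-1/3+o(1)}$. Suppose that $\mu>0$. By Remez's inequality, $|G''|\ge(\eta/16)^k\mu=N^{-o(1)}\mu$ outside $O(k)$ intervals of total length at most $\eta N/4$. We apply the second derivative test on each remaining interval and each residue class modulo $q$. This gives
\[
\eta N/2\le N^{o(1)}\big(N\mu^{1/2}+\mu^{-1/2}\big),
\]
so $\mu\le N^{-2+o(1)}$. By \eqref{eq:bern}, we have $|\alpha_j-a_j/q|\le N^{o(1)-j}$ for $2\le j\le k$.

It follows that $G(t)-\alpha_1t$ has variation at most $N^{o(1)}$ on $[0,N]$. Summation by parts in each residue class gives $\eta N\|q\alpha_1\|\le N^{o(1)}$. Thus the same approximation holds for $j=1$, with a suitable $a_1$. Cancel the common factor of $a_1,\dots,a_k,q$ and apply \eqref{eq:factor}. The normalized complete sum and the integral are both at least $\eta/2$ in absolute value, and \eqref{eq:hua} completes the proof of Theorem \ref{thm:weyl}. \qed

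\section{One frequency: Proof of Proposition \ref{prop:compare} for nonresonant functions}\label{sec:one}

Let $h$ be nonresonant, let $N$ be large, and put $L=\log N$. Let $\ell$ be the power of two in $(\frac12Ne^{-\sqrt L},Ne^{-\sqrt L}]$.

\begin{lemma}\label{lem:one}
Let $x\in[N,2N]$ be an integer and let $|\xi|\le H$. If $|\sum_{x<n\le x+\ell}e(\xi h(n))|\ge\eta_N\ell$, then $|\xi|h(x)\le N^{o(1)}$.
\end{lemma}

\begin{proof}
Put $k=\lceil10L^{c-1}\rceil$ and $K=\lceil10L^{c-1/2}\rceil$. Put $V=(C/\eta_N)^K$, with $C$ a large absolute constant. Since $c-1/2+\chi<1$, we have $V=N^{o(1)}$.

\smallskip
\paragraph{\textbf{Step 1: Approximation by a rational polynomial}}
Repeated bisection gives intervals $(x,x+\ell]=I_0\supset I_1\supset\dots\supset I_r$, with $\frac12N^{1/2}<|I_r|\le N^{1/2}$, on each of which the average of $e(\xi h(n))$ is at least $\eta_N$ in absolute value. By \eqref{eq:holo}, the function $\xi h$ is within $1/N$ of its Taylor polynomial $P$ of degree $K$ on the disc $|z-x|\le\ell$. On $I_r$ it is also within $1/N$ of a polynomial of degree $k$. Theorem \ref{thm:weyl} provides
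\[
R(t)=\sum_{j=0}^kr_jt^j,\qquad r_1,\dots,r_k\in q^{-1}\Z,\qquad q\le N^{o(1)},
\]
such that the oscillation of $P-R$ on $I_r$ is at most $V$.

Suppose that the oscillation on $I_{i+1}$ is at most $V$. By \eqref{eq:bern}, the variation of $P-R$ on $I_i$ is at most $KC^KV=N^{o(1)}$. By \eqref{eq:factor}, the mean value of $e(P-R)$ over the real interval $I_i$ is at least $\eta_N/2$ in absolute value. Then \eqref{eq:hua} bounds the oscillation on $I_i$ by $2K(64/\eta_N)^K\le V$. By induction the bound holds on $I_0$. Adjusting $r_0$ and using \eqref{eq:bern} once more, we get $|\xi h(z)-R(z)|\le N^{o(1)}$ for $|z-x|\le\ell$.

Write $z=xe^w$ and apply Cauchy's estimates on $|w|\le\ell/(8N)$. Taking at most $2k+2$ derivatives costs a factor $\exp(O(k\sqrt L))=N^{o(1)}$. Hence
\begin{equation}\label{eq:test}
\Big|\xi\,\mathfrak p(x\partial_x)h(x)-\sum_{j=0}^k\mathfrak p(j)r_jx^j\Big|\le N^{o(1)}
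\end{equation}
for every monic polynomial $\mathfrak p$ of degree at most $2k+2$ with all its roots in $[0,k]$.

\smallskip
\paragraph{\textbf{Step 2: The class $\mathcal P$}}
Here $\mathfrak p(x\partial_x)h(x)=\int\mathfrak p(s)x^s\,d\sigma(s)$. Taking $\mathfrak p(s)=\prod_{i=0}^k(s-i)^2$ in \eqref{eq:test} gives
\begin{equation}\label{eq:positive}
|\xi|\int\mathfrak p(s)x^s\,d\sigma(s)\le N^{o(1)}.
\end{equation}
For some fixed $s_0\in(0,1]$, the measure $\sigma$ charges a compact subset of $[2s_0,\infty)\setminus\Z$. On that set $\mathfrak p\gtrsim1$, uniformly in $k$. Since $\mathfrak p\ge0$, we obtain $|\xi|\le N^{-2s_0+o(1)}$.

Next, for $j\in[k]$, apply \eqref{eq:test} to $\mathfrak p(s)/(s-j)^2$. Estimate the integral by \eqref{eq:positive} where $|s-j|\ge s_0$, and trivially elsewhere. This gives
\[
|r_j|x^j\le N^{o(1)}\big(1+|\xi|x^{j+s_0}\big).
\]
So $|r_j|\le N^{-s_0+o(1)}<1/q$, and $r_j=0$. Finally, \eqref{eq:test} applied to $s^2$ gives $|\xi|\int s^2x^s\,d\sigma(s)\le N^{o(1)}$. For large $x$ this integral is at least $h(x)-\sigma(\R)x\ge h(x)/2$.

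\smallskip
\paragraph{\textbf{Step 3: The class $\mathcal A$}}
Put $u=\log x$ and $\tau=\rho'(u)$. By the bounds in Section \ref{sub:h},
\begin{equation}\label{eq:nearpower}
h(xe^w)=h(x)e^{\tau w}(1+\delta(w)),\qquad\text{where }|\delta(w)|\le1/4\text{ for }|w|\le2\log u.
\end{equation}
Let $j$ be the degree of $R$, with $j=0$ if $R$ is constant. We claim that $j\le\tau-1$. This is clear for $j=0$. If $j\ge1$, apply \eqref{eq:test} to $s(s-1)\cdots(s-j+1)$. By \eqref{eq:nearpower} and Cauchy's estimates, $x^j|h^{(j)}(x)|\le N^{o(1)}h(x)$. Since $|r_j|\ge1/q$, we get $x^j\le N^{o(1)}h(x)$. Thus $j\le\rho(u)/u+1\le\tau-1$.

Now take $\mathfrak p(s)=\prod_{i=0}^j(s-i)$, for which the sum in \eqref{eq:test} vanishes. We have
\[
\mathfrak p(x\partial_x)h(x)=h(x)\,\mathfrak p(\tau)\Big[\prod_{i=0}^j\Big(1+\frac{\partial_w}{\tau-i}\Big)(1+\delta)\Big](0).
\]
Since $\sum_{i\le j}(\tau-i)^{-1}\le1+\log(k+1)\le\log u$, the coefficient of $\partial_w^l$ in the product is at most $(\log u)^l/l!$. Also $|\delta^{(l)}(0)|\le\frac14l!(2\log u)^{-l}$. The bracket is therefore at least $1/2$, and $\mathfrak p(\tau)\ge1$. So \eqref{eq:test} gives $|\xi|h(x)\le N^{o(1)}$.
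\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare} for nonresonant $h$]
Let $N<N'\le2N$ and $|\xi|\le H$. Split $(N,N']$ into the interval where $|\xi|h\le N^{1/2}$ and the interval where $|\xi|h>N^{1/2}$. On the first, the sum and the integral of $e(\xi h)$ differ by $O(N^{1/2})$.

On the second, $|\xi h'|\ge\frac12N^{-1/2}$ and $h'$ is monotone, so the integral is $O(N^{1/2})$. The sum is at most $\eta_NN+\ell\lesssim\eta_NN$, by Lemma \ref{lem:one} applied to consecutive blocks of length $\ell$. Adding over dyadic ranges, we get
\[
\sup_{|\xi|\le H}|m_N^h(\xi)-\widetilde m_N^h(\xi)|\lesssim\eta_N.
\]
Since $\sum_{N\in\D}\eta_N^\vartheta<\infty$, the proposition follows from \eqref{eq:interp}.
\end{proof}

\section{Multifrequency circle method: polynomials of large height}\label{sec:poly}

Call $R(x)=\sum_{j\in[k]}r_jx^j$ \emph{primitive} if the $r_j$ are nonnegative integers with greatest common divisor one and $r_k\ne0$. Put $t=t(R)\coloneqq2+\log R(1)$ and $\D_R\coloneqq\{N\in\D:N\ge e^{10t}\}$.

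\begin{proposition}\label{prop:poly}
Fix $C_0\ge1$ and $p\in(1,\infty)$. Let $R$ be primitive of degree $k\le C_0t^{1/3}$, with $t$ sufficiently large. If the Fourier transform of $\Psi\in L^1(\R)$ is supported in $[-C_0e^{-t},C_0e^{-t}]$, then
\[
\big\|\sup_{N\in\D_R}|D_N^R(\Psi*F)|\big\|_{L^p(\R)}\lesssim t^{-2}\|\Psi\|_{L^1(\R)}\|F\|_{L^p(\R)}.
\]
The implicit constant does not depend on $R$ or $\Psi$.
\end{proposition}

We follow the scheme of Bourgain \cite{B3}, keeping track of the degree. In this section we omit the superscript $R$, constants may depend on $C_0$, and $N$ ranges over $\D_R$. An operator on $\Z$ also acts on each coset $x+\Z$, and hence on $L^p(\R)$, with the same symbol and the same maximal bounds. We identify symbols with their operators.

We need Bourgain's multifrequency inequality \cite[Section 4]{B3}. If $U_i$ is the $2^{-i}$-neighbourhood of a fixed set of $J$ points in $\R/\Z$, then
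\begin{equation}\label{eq:bourgain}
\big\|\sup_i|\mathcal F^{-1}(\one_{U_i}\mathcal Ff)|\big\|_{\ell^2}\lesssim(\log2J)^2\|f\|_{\ell^2},
\end{equation}
where $\mathcal F$ is the Fourier transform on $\Z$.

\subsection{Major and minor arcs}
Put $S(a/q)=q^{-1}\sum_{n\in[q]}e(aR(n)/q)$. Since $R(N)\le2r_kN^k$, inequality \eqref{eq:hua} gives, for $\gcd(a,q)=1$,
\begin{equation}\label{eq:SI}
|S(a/q)|\le e^{Ck}q^{-1/k},\qquad|\widetilde m_N(\beta)|\lesssim(|\beta|R(N))^{-1/k}.
\end{equation}
Trivially $|\widetilde m_N(\beta)-1|\lesssim|\beta|R(N)$. By \eqref{eq:factor},
\begin{equation}\label{eq:major}
m_N(a/q+\beta)=S(a/q)\widetilde m_N(\beta)+O\big(q(1+|\beta|R(N))/N\big).
\end{equation}

Let $\mathfrak M(Q,N)$ be the set of points within $Q/R(N)$ of a fraction with denominator at most $Q$. We claim that
\begin{equation}\label{eq:minor}
|m_N(\zeta)|\le\eta\qquad\text{if }\eta_N\le\eta\le1\text{ and }\zeta\notin\mathfrak M(e^{Ck^2}\eta^{-k},N).
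\end{equation}
Indeed, if $|m_N(\zeta)|>\eta$, Theorem \ref{thm:weyl} gives $q\le e^{Ck^2}\eta^{-k}$ with $\|q\zeta r_j\|\le q(C/\eta)^kN^{-j}$ for all $j$. There are integers $u_j$ with $\sum u_jr_j=1$ and $|u_j|\le R(1)$. Hence $r_k\|q\zeta\|\le e^{2t}N^{-1+o(1)}<1/2$. It follows that $r_k\|q\zeta\|=\|q\zeta r_k\|$, and the bound for $j=k$ proves \eqref{eq:minor}.

\subsection{Estimates in $\ell^2$}
Fix an even smooth function $\varphi$ with $\one_{[-1/8,1/8]}\le\varphi\le\one_{[-1/4,1/4]}$. For integers $s\ge0$, define the periodic symbols
\[
M_N^s(\zeta)\coloneqq\sum_{\substack{2^{s-1}<q\le2^s\\ \gcd(a,q)=1}}S(a/q)\,\widetilde m_N(\zeta-a/q)\,\varphi(4^s(\zeta-a/q)).
\]
The terms have disjoint supports.

\begin{lemma}\label{lem:l2}
We have $|m_N-\sum_{s\ge0}M_N^s|\lesssim\eta_N$. For $s\ge t$ we also have
\[
\big\|\sup_N|M_N^sf|\big\|_{\ell^2}\lesssim\exp(-c_1s^{2/3})\|f\|_{\ell^2}.
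\]
\end{lemma}

\begin{proof}
Let $Q=N^{1/10}$. At most one fraction satisfies $q\le Q$ and $|\zeta-a/q|\le Q/R(N)$. If there is one, its cutoff equals $1$ at $\zeta$, and by \eqref{eq:major} its term equals $m_N(\zeta)+O(Q^2/N)$. If there is none, then $|m_N(\zeta)|\le\eta_N$ by \eqref{eq:minor}. By \eqref{eq:SI}, all the other terms contribute $O(e^{Ck}Q^{-1/k}\log N)$. This is $O(\eta_N)$, because $k\lesssim(\log N)^{1/3}$.

For the second assertion, replace $\widetilde m_N(\beta)$ by $\one_{|\beta|\le2^{-i}}$, where $2^i\le R(N)<2^{i+1}$. The squares of the errors have sum $O(k)$ over $N\in\D_R$, uniformly in $\beta$. A square function estimate and \eqref{eq:bourgain} bound the maximal norm by $O(e^{Ck}2^{-s/k}(s^2+\sqrt k))$. This suffices, since $k\lesssim s^{1/3}$.
\end{proof}

\subsection{Estimates in $\ell^p$}
The next lemma is a quantitative form of the positivity argument in \cite[Section 7]{B3}.

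\begin{lemma}\label{lem:partial}
Let $p\in(1,\infty)$ and $s\ge t$, and let $\mathcal N\subseteq\D_R$ have $O(4^s)$ elements. Then
\[
\big\|\max_{N\in\mathcal N}|B_Nf|\big\|_{\ell^p}\lesssim s^C\|f\|_{\ell^p}.
\]
\end{lemma}

\begin{proof}
Fix an integer $r\ge2$ with $r'\coloneqq r/(r-1)<p$. Put
\[
Q_1=e^s,\qquad Q_l=Q_{l-1}^{20rk}\quad(2\le l\le r),\qquad Z=\exp\big((\log Q_r)^{1/\chi}\big).
\]
Then $\log Z\le s^C$ and $Z\ge Q_r^{10r}$. For $N\ge Z$ we have $\eta_N\le1/Q_r$. So \eqref{eq:minor} gives $|m_N|\le Q_{l-1}^{-10r}$ outside $\mathfrak M(Q_l,N)$.

There are $O(\log Z)$ scales below $Z$, and we treat them one at a time. The others split into $O(\log Z)$ families $Z\le N_1<\dots<N_J$ with $N_{i+1}\ge ZN_i$. By interpolation with $\ell^\infty$, it suffices to prove weak type $(r',r')$ with constant $O(1)$ for each family. Partitioning a level set and using H\"older's inequality reduces this to the bound
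\begin{equation}\label{eq:dual}
\|u\|_{\ell^r}^r\lesssim|E|,\qquad\text{where }u=\sum_{i\in[J]}u_i,\quad u_i=B_{N_i}^*\one_{E_i},
\end{equation}
for disjoint finite sets $E_i$ with union $E$. Since $0\le u_i\le1$, we have
\begin{equation}\label{eq:expand}
u^r\le r!\sum_{i_1<\dots<i_r}u_{i_1}\cdots u_{i_r}+r^2u^{r-1}.
\end{equation}

Fix $i_1<\dots<i_r$. For $2\le l\le r$, let $\Pi_l$ have symbol $\sum\varphi(R(N_{i_l})(\zeta-a/q)/(8Q_l))$, where the sum runs over reduced fractions with $q\le Q_l$. This symbol takes values in $[0,1]$ and equals $1$ on $\mathfrak M(Q_l,N_{i_l})$. Therefore
\[
\|u_{i_l}-\Pi_lu_{i_l}\|_{\ell^2}\le Q_{l-1}^{-10r}|E|^{1/2}.
\]
Counting fractions also gives $\|\Pi_lu_{i_l}\|_{\ell^\infty}\lesssim Q_l^2$. Put $U=\prod_{l=2}^ru_{i_l}$ and $U'=\prod_{l=2}^r\Pi_lu_{i_l}$. Replacing the factors in increasing order of $l$ gives $\|U-U'\|_{\ell^2}\lesssim Q_1^{-8r}|E|^{1/2}$. In particular $\|U'\|_{\ell^2}\lesssim|E|^{1/2}$.

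Every frequency of $U'$ has the form $a/q+\beta$ with $q\le Q_r^r$ and $|\beta|\le2rQ_r/R(N_{i_2})$. We have $R(N_{i_2})\ge ZR(N_{i_1})$. So at such a frequency \eqref{eq:major} shows that $m_{N_{i_1}}$ and $m_{N_1}$ both equal $S(a/q)+O(Q_r^r/Z)$. Consequently
\[
\langle u_{i_1},U\rangle=\langle B_{N_1}^*\one_{E_{i_1}},U\rangle+O(e^{-8rs}|E|).
\]
We sum over the $O(4^{rs})$ tuples and use \eqref{eq:expand} and positivity. This gives
\[
\|u\|_{\ell^r}^r\lesssim\langle B_{N_1}^*\one_E,u^{r-1}\rangle+|E|+\|u\|_{\ell^{r-1}}^{r-1}.
\]
The first term is at most $|E|^{1/r}\|u\|_{\ell^r}^{r-1}$. Since $\|u\|_{\ell^1}=|E|$, the last is at most $\varepsilon\|u\|_{\ell^r}^r+C_\varepsilon|E|$ for any $\varepsilon>0$. This proves \eqref{eq:dual}.
\end{proof}

\begin{lemma}\label{lem:lp}
For $p\in(1,\infty)$ we have $\|\sup_{N\in\D_R}|B_Nf|\|_{\ell^p}\lesssim t^C\|f\|_{\ell^p}$.
\end{lemma}

\begin{proof}
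For an integer $s\ge t$, put $W=(2^s)!$. Let $K_N^s=m_N$ for $N\le W^2$, and let
\[
K_N^s(\zeta)=\sum_{a\in\Z}S(a/W)\,\widetilde m_N(\zeta-a/W)\,\varphi(W\zeta-a)\qquad\text{for }N>W^2.
\]

\smallskip
\paragraph{\textbf{Step 1: Bounds for $K_N^s$}}
Let $\omega_N$ be the kernel on $\R$ with symbol $\widetilde m_N(\beta)\varphi(W\beta)$. For $N>W^2$, the kernel of $K_N^s$ on $\Z$ is the average over $n\in[W]$ of
\[
W\one_{y\equiv R(n)\ (\mathrm{mod}\ W)}\,\omega_N(y).
\]
Since $R$ is convex, the kernel of $\widetilde B_N$ is an average of the functions $v^{-1}\one_{[0,v]}$. So $|\omega_N(y)|$ is dominated by an average of the functions $Cv^{-1}(1+|y|/v)^{-2}$ with $v\ge W$. The Hardy--Littlewood maximal inequality on residue classes modulo $W$ now bounds the supremum over $N>W^2$ with constant $O(1)$. Lemma \ref{lem:partial} covers $N\le W^2$. Thus, for every $p\in(1,\infty)$,
\begin{equation}\label{eq:Kp}
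\big\|\sup_N|K_N^sf|\big\|_{\ell^p}\lesssim s^C\|f\|_{\ell^p}.
\end{equation}

\smallskip
\paragraph{\textbf{Step 2: The error in $\ell^2$}}
For $N>W^2$, write $K_N^s=K_N'+K_N''$, where $K_N'$ collects the fractions with reduced denominator at most $2^s$. Then
\[
m_N-K_N^s=\Big(m_N-\sum_{j\ge0}M_N^j\Big)+\sum_{j>s}M_N^j+\Big(\sum_{j\le s}M_N^j-K_N'\Big)-K_N''.
\]
The first two terms are controlled by Lemma \ref{lem:l2}. In the third, the cutoffs agree within $1/(8W)$ of each fraction, so it is $O(s(W/N)^{1/k})$. Its sum over $N>W^2$ is $O(skW^{-1/k})$.

The symbol $K_N''$ is a product of two factors. One is independent of $N$ and bounded by $e^{Ck}2^{-s/k}$. The other has kernel $W\one_{W\Z}\,\omega_N$, whose maximal function was bounded in Step 1. Altogether,
\begin{equation}\label{eq:K2}
\big\|\sup_N|(B_N-K_N^s)f|\big\|_{\ell^2}\lesssim\exp(-c_1s^{2/3})\|f\|_{\ell^2}.
\end{equation}

Interpolation between \eqref{eq:Kp} and \eqref{eq:K2} shows that the maximal norms of $K_N^{s+1}-K_N^s$ on $\ell^p$ have sum $O(1)$. Since $B_N=K_N^{\lceil t\rceil}+\sum_{s\ge t}(K_N^{s+1}-K_N^s)$, the lemma follows.
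\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
For $|\zeta|\le C_0e^{-t}$ we have $M_N^0(\zeta)=\widetilde m_N(\zeta)$. For such $\zeta$ and $1\le s\le t$ we have $M_N^s(\zeta)=0$, because this symbol is supported in $|\zeta|\ge2^{-s-1}$. By Lemma \ref{lem:l2}, the maximal operator in the proposition has norm on $L^2(\R)$ at most a constant times
\[
\Big(\sum_{N\in\D_R}\eta_N+\sum_{s>t}\exp(-c_1s^{2/3})\Big)\|\Psi\|_1\lesssim\exp(-t^\chi)\|\Psi\|_1.
\]
By Lemma \ref{lem:lp} and the Hardy--Littlewood inequality for $\widetilde B_N$, its norm on $L^{p_0}(\R)$ is $O(t^C\|\Psi\|_1)$ for each fixed $p_0\in(1,\infty)$. Interpolation completes the proof.
\end{proof}

\section{Power series: Proof of Proposition \ref{prop:compare} in the remaining case}\label{sec:series}

We first need an oscillatory integral estimate that does not depend on the degree of a tail of constant sign.

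\begin{lemma}\label{lem:osc}
Let $G(u)=\sum_{j\ge1}\gamma_ju^j$ be a real entire function whose coefficients with $j>k$ are all nonnegative or all nonpositive. Suppose that $|\int_0^1e(G(u))\,du|\ge\varepsilon>0$, and put $\delta=\varepsilon/(10k)$. Then $\sum_j|\gamma_j|\delta^j\le\delta^{-Ck}$.
\end{lemma}

\begin{proof}
We may assume that the tail $G_2(u)=\sum_{j>k}\gamma_ju^j$ has nonnegative coefficients. By Rolle's theorem, $[0,1]$ splits into at most $k$ intervals on which $G'$ is monotone. The set where $|G'|\ge1/\delta$ contributes at most $2k\delta$ to the integral. So $|G'|\le1/\delta$ on some interval $[u_0,u_0+2\delta]\subseteq[0,1]$.

Taking the $k$-th difference of $G'$ on the right half of this interval, we find $u_1\in[u_0+\delta,1]$ with
\[
G^{(k+1)}(u_1)\le(2k/\delta)^k/\delta\le\delta^{-3k}.
\]
Termwise comparison shows that $G_2$ and $G_2'$ are at most $\delta^{-3k}$ on $[0,u_1]$. This bounds $G_2(\delta)$. It also shows that the polynomial $G'-G_2'$ is bounded by $2\delta^{-3k}$ on $[u_0,u_0+\delta]$, and then \eqref{eq:bern} bounds its coefficients by $\delta^{-Ck}$.
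\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:compare} for power series]
The constant term only translates $F$, so let $h(x)=\sum_{j\ge1}\alpha_jx^j$. Taking $u=j^2$ in $\alpha_je^{ju}\le h(e^u)\lesssim\exp(u^c)$ gives
\begin{equation}\label{eq:coef}
\alpha_j\lesssim\exp(-j^3/2).
\end{equation}
Throughout, $N$ exceeds a large constant. With $K=\lceil5(\log N)^{c-1}\rceil$, we have $\sum_{j>K}\alpha_jN^j\le N^{-K}h(N^2)\le N^{-2}$.

Let $|\xi|\le H$. If $|\xi|h(N)\le N^{1/2}$, then $m_N^h(\xi)-\widetilde m_N^h(\xi)=O(N^{-1/2})$. Otherwise \eqref{eq:hua} gives $|\widetilde m_N^h(\xi)|\lesssim N^{-1/(3K)}\lesssim\eta_N$. Call $(N,\xi)$ a \emph{resonance} if $|\xi|h(N)>N^{1/2}$ and $|m_N^h(\xi)|>\eta_N$. Away from resonances, the symbol of $D_N^h$ is $O(\eta_N)$.

\smallskip
\paragraph{\textbf{Step 1: The polynomial attached to a resonance}}
At a resonance, Theorem \ref{thm:weyl} gives $q\le N^{o(1)}$ and integers $a_j$, equal to zero for $j>K$, such that
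\begin{equation}\label{eq:res}
\sum_{j\ge1}|\xi\alpha_j-a_j/q|N^j\le N^{o(1)}.
\end{equation}
The $a_j$ are not all zero, and the nonzero ones have the sign of $\xi$. Hence $a_j=br_j$, where $R(x)=\sum_{j\in[k]}r_jx^j$ is primitive and $b\ne0$ is coprime to $q$. We say that $R$ is \emph{attached} to the resonance and to the scale $N$. Write $t=t(R)$.

By \eqref{eq:res}, $bR(1)/q=\xi h(1)+O(N^{-1+o(1)})$. Together with \eqref{eq:res}, this gives
\begin{equation}\label{eq:sizes}
e^t\lesssim q\le N^{o(1)},\qquad|\xi|\gtrsim\frac1q,\qquad\Big|\frac{r_j}{R(1)}-\frac{\alpha_j}{h(1)}\Big|\le N^{-1/2}\le e^{-5t}\quad\text{for all }j\ge1.
\end{equation}
In particular $N\ge e^{10t}$, and $\theta\coloneqq\alpha_k/r_k$ is comparable to $e^{-t}$. Since $\theta\le\alpha_k$, inequality \eqref{eq:coef} gives $k\lesssim t^{1/3}$.

For distinct primitive polynomials $R$ and $R^\circ$, the vectors $(r_j/R(1))_j$ and $(r_j^\circ/R^\circ(1))_j$ differ by at least $1/(R(1)R^\circ(1))$ in some coordinate. So \eqref{eq:sizes} shows that each interval $[m,m+1)$ contains $t(R)$ for at most one attached polynomial $R$. Therefore
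\begin{equation}\label{eq:sumR}
\sum_{R\text{ attached}}t(R)^{-2}<\infty.
\end{equation}

Write $h-\theta R=E=\sum_je_jx^j$ and $E^*(x)=\sum_j|e_j|x^j$. Then $e_k=0$, and $e_j=\alpha_j$ for $j>k$. Since $h$ is transcendental, there is a unique $N_R\in(0,\infty)$ with $E^*(N_R)=1$. Note that $E^*(x)/x$ is nondecreasing.

\smallskip
\paragraph{\textbf{Step 2: Scales on which $h$ is almost a polynomial}}
For an attached $R$, let $\mathcal N_R$ be the finite set of $N\in\D_R$ with $N\le e^{-t}N_R$. For these $N$, the symbols of $D_N^h$ and $D_N^{\theta R}$ differ on $[-H,H]$ by $O(E^*(N))=O(N/N_R)$. By \eqref{eq:interp}, these differences contribute $O(e^{-\vartheta t})$ in total.

After a dilation, Proposition \ref{prop:poly} applies to $D_N^{\theta R}(\psi*F)$, with $\Psi(x)=\theta\psi(\theta x)$. Hence
\begin{equation}\label{eq:polyscales}
\big\|\sup_{N\in\mathcal N_R}|D_N^h(\psi*F)|\big\|_p\lesssim t^{-2}\|F\|_p.
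\end{equation}
The finitely many $R$ for which $t$ is too small for that proposition affect only the constant.

\smallskip
\paragraph{\textbf{Step 3: The remaining scales}}
Let $(N,\xi)$ be a resonance with attached polynomial $R$, and put $\beta=\xi\theta-b/q$. Then $\xi h=bR/q+\beta R+\xi E$. By \eqref{eq:factor} and \eqref{eq:res}, we have $|m_N^h(\xi)|\le\varepsilon+N^{-1/2}$, where
\[
\varepsilon\coloneqq|S(b/q)|\,\Big|\int_0^1e\big(\beta R(Nu)+\xi E(Nu)\big)\,du\Big|.
\]
We may assume that $\varepsilon>0$. By \eqref{eq:hua} and \eqref{eq:sizes},
\begin{equation}\label{eq:eps}
\varepsilon\lesssim e^{Ck-t/k},\qquad|\xi|^{-1}\lesssim q\le e^{Ck^2}\varepsilon^{-k}.
\end{equation}

Apply Lemma \ref{lem:osc} to the phase of the integral, with $\delta=\varepsilon/(10k)$. Its $k$-th coefficient is $\beta r_kN^k$, so $|\beta|R(N)\le\delta^{-Ck}$. The triangle inequality then gives $|\xi|E^*(\delta N)\le\delta^{-Ck}$. Since $\delta N/N_R\le\max\{1,E^*(\delta N)\}$, the second bound in \eqref{eq:eps} yields $N/N_R\lesssim e^{Ck^2}\varepsilon^{-Ck}$. In other words,
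\[
\varepsilon\lesssim e^{Ck}(N_R/N)^{c_1/k}.
\]
Combining this with the first bound in \eqref{eq:eps} and with $k\lesssim t^{1/3}$, we obtain
\[
\varepsilon\lesssim\varepsilon(R,N)\coloneqq\exp(-c_1t^{2/3})\min\{1,N_R/N\}^{c_1/k}.
\]

Let $\D'$ be the set of large $N\in\D$ lying in no $\mathcal N_R$. If $R$ is attached to $N\in\D'$, then $N>e^{-t}N_R$. By \eqref{eq:interp} and \eqref{eq:sumR}, the sum over $N\in\D'$ of the norms of $F\mapsto D_N^h(\psi*F)$ on $L^p(\R)$ is at most a constant times
\[
\sum_{N\in\D}\eta_N^\vartheta+\sum_R\sum_{\substack{N\in\D\\N>e^{-t}N_R}}\varepsilon(R,N)^\vartheta\lesssim1+\sum_R(t+k)\exp(-c_1\vartheta t^{2/3})<\infty.
\]

We have now covered all large elements of $\D$ by finite sets, namely the sets $\mathcal N_R$ and the singletons of $\D'$. By the last display, \eqref{eq:polyscales} and \eqref{eq:sumR}, the corresponding maximal operators have summable norms. Each of these sets is disjoint from $[M,\infty)$ for large $M$, so the proposition follows.
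\end{proof}

\section{Proof of Theorem \ref{thm:mainq}}\label{sec:final}

If $h$ is nonresonant, put $h_1=h$. Otherwise put $h_1(x)=\int_{[0,\infty)}x^s\,d\sigma(s)$, which is a power series as in Theorem \ref{thm:main}. In both cases $h-h_1\to0$, and Proposition \ref{prop:compare} applies to $h_1$.

\smallskip
\paragraph{\textbf{Step 1: Smoothed averages}}
Let $\phi$ be a continuous function with compactly supported Fourier transform and $|\phi(y)|\lesssim(1+|y|)^{-2}$. Define
\[
f_\phi(x,y)\coloneqq\sum_{m\in\Z}\phi(y-m)f(T^mx),
\]
and
\[
A_N^\phi f(x)\coloneqq\frac1N\sum_{n\in[N]}f_\phi(x,h_1(n)),\qquad\widetilde A_N^\phi f(x)\coloneqq\frac1N\int_0^Nf_\phi(x,h_1(y))\,dy.
\]

For the shift $Tx=x+1$ on $\Z$, we have $f_\phi(x,y)=F(x+y)$, where $F=\sum_mf(m)\phi(\cdot-m)$ satisfies $\|F\|_{L^p(\R)}\lesssim\|f\|_{\ell^p}$. Choose $\psi$ as in Proposition \ref{prop:compare} with $\psi*\phi=\phi$. Then $(A_N^\phi-\widetilde A_N^\phi)f$ is the restriction to $\Z$ of $\psi*D_N^{h_1}(\psi*F)$. Convolution with $|\psi|$ maps $L^p(\R)$ boundedly into $\ell^p(\Z)$. Proposition \ref{prop:compare} and Calder\'on's transference principle \cite{Cal} therefore give, in every system,
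\begin{equation}\label{eq:transfer}
\big\|\sup_{N\in\D,\,N\ge M}|(A_N^\phi-\widetilde A_N^\phi)f|\big\|_{L^p(X)}\lesssim_\phi\varepsilon_M\|f\|_{L^p(X)}.
\end{equation}
In particular, the difference tends to zero almost everywhere along $\D$.

\smallskip
\paragraph{\textbf{Step 2: The continuous averages}}
We have $f_\phi(x,y+1)=f_\phi(Tx,y)$, and $\sup_{0\le y\le1}|f_\phi(\cdot,y)|$ belongs to $L^p(X)$. Birkhoff's theorem gives
\[
\lim_{U\to\infty}\frac1U\int_0^Uf_\phi(x,y)\,dy=f^*(x)\int_\R\phi\qquad\text{almost everywhere}.
\]
These means obey a maximal inequality on $L^p(X)$, and both facts persist if the integration starts from another fixed point.

The function $h_1$ is convex and increasing on some half-line $[y_0,\infty)$. So the image of Lebesgue measure on $[y_0,N]$ has a nonincreasing density on $[h_1(y_0),h_1(N)]$. Integration by parts shows that $\widetilde A_N^\phi f$ has the same limit and also obeys a maximal inequality. By \eqref{eq:transfer}, both conclusions hold for $A_N^\phi f$ along $\D$.

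\smallskip
\paragraph{\textbf{Step 3: Removing the smoothing}}
We may assume that $f\ge0$. Given $\varepsilon\in(0,1/4)$, the Beurling--Selberg construction \cite{Vaaler} provides functions $\phi_\pm$ as in Step 1 with
\[
\phi_-\le\one_{[\varepsilon,1-\varepsilon]},\qquad\one_{[-\varepsilon,1+\varepsilon]}\le\phi_+,\qquad\Big|\int_\R\phi_\pm-1\Big|\le3\varepsilon.
\]
As soon as $|h(n)-h_1(n)|<\varepsilon$, we have
\[
f_{\phi_-}(x,h_1(n))\le f\big(T^{\lfloor h(n)\rfloor}x\big)\le f_{\phi_+}(x,h_1(n)).
\]
The finitely many other terms contribute an $L^p$ function divided by $N$. This proves the maximal inequality along $\D$. Letting $\varepsilon\to0$ proves that $A_{N;T}^{\lfloor h\rfloor}f\to f^*$ almost everywhere along $\D$.

Finally, $NA_{N;T}^{\lfloor h\rfloor}f$ is nondecreasing in $N$. This gives \eqref{eq:max}, and it shows that all limit points of the full sequence of averages lie in $[f^*/\lambda,\lambda f^*]$. Letting $\lambda\to1$ proves Theorem \ref{thm:mainq}. Theorem \ref{thm:main} is the case $\sigma=\sum_j\alpha_j\delta_j$, since $L^\infty\subseteq L^2$ on a probability space. \qed

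\begin{remark}[The sign condition cannot be dropped]\label{rem:signs}
We construct polynomials $h_\nu$ with $h_\nu(0)=0$ and $h_\nu'>0$ on $[0,\infty)$, starting from the polynomial $x$. Let $\alpha x^m$ be the leading term of $h_\nu'$. By the Weierstrass theorem, there is a nonconstant polynomial $g_\nu$, positive on $\R$ and with $g_\nu(0)=1$, such that
\[
\Big|\int_0^yu^mg_\nu(u)\,du-i\Big|\le\frac1{10}\qquad\text{for }y\in[4^i/2,4^i]\text{ and }i\in[\nu].
\]
Put $h_{\nu+1}'(x)=h_\nu'(x)g_\nu(x/X_\nu)$ and $U_\nu=\alpha X_\nu^{m+1}$. As $X_\nu\to\infty$, the function $h_{\nu+1}(X_\nu y)/U_\nu$ tends locally uniformly to this integral, while $h_{\nu+1}$ tends locally uniformly to $h_\nu$.

Choose the integers $X_\nu$ to increase sufficiently fast. Then $h'=\prod_\nu g_\nu(\cdot/X_\nu)$ is a canonical product of genus zero with $O(\log\log r)$ zeros in $|z|\le r$. So $h$ has logarithmic order less than every $c_0>1$. We can also arrange that $h'(x)\ge x^{m-1}$ for $X_\nu^{1/2}\le x\le X_{\nu+1}^{1/2}$, so that $h$ is superpolynomial, and that
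\[
|\lfloor h(n)\rfloor-iU_\nu|\le U_\nu/4\qquad\text{for }4^iX_\nu/2\le n\le4^iX_\nu\text{ and }i\in[\nu].
\]

Take the shift on $\Z$ and $f=\one_{[-U_\nu/2,U_\nu/2]}$. The maximal function of $f$ is at least $1/2$ on each of the $\nu$ disjoint intervals $|x+iU_\nu|\le U_\nu/4$. Hence no weak type $(p,p)$ inequality holds for $p<\infty$. Universal $L^p$-goodness implies such an inequality, by the principles of Sawyer and Conze (see \cite{RW}). So $(\lfloor h(n)\rfloor)_{n\in\Z_+}$ is not universally $L^p$-good for any $p<\infty$.
\end{remark}

\end{document}
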